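\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calM}{\mathcal M}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\newcommand{\calI}{\mathcal I}
\newcommand{\calR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Blowup for Keller--Segel with logistic damping]{Self-similar blowup for the fully parabolic Keller--Segel system with logistic damping}
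\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quadratic logistic damping $-\mu\rho^2$ need not prevent finite-time blowup in the fully parabolic Keller--Segel system. In dimensions $d=3,4$, on $\RR^d$ or on any smooth bounded domain, we construct smooth nonnegative solutions of finite mass that blow up at a prescribed point. This is done for every relaxation time $\tau$ of the signal when $\mu>0$ is small, and for every $\mu<\frac{d-2}{d}$ when $\tau\ge0$ is small. The second range is sharp at $\tau=0$, where blowup on $\RR^3$ was obtained by Liu, Wang and Zhou. For $d\ge5$ we prove the same on balls and on $\RR^d$, apart from one sequence of values of $\mu$ in the second range. The main step is the construction of exact self-similar solutions with the natural scaling of the system.
\end{abstract}

\maketitle

\section{Introduction}

Cells that follow a signal secreted by themselves tend to aggregate, while competition removes cells where their density is high. A standard model for these two effects is the Keller--Segel system with logistic damping
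\begin{equation}\label{KSD}\tag{KS-D}
\begin{cases}
\pa_t\rho=\Delta\rho-\na\cdot(\rho\na c)+\lambda\rho-\mu\rho^2,\\
\tau\pa_tc=\Delta c-\alpha c+\rho,
\end{cases}\qquad x\in\Omega,
\end{equation}
where $\rho$ is the cell density, $c$ is the signal, $\tau,\mu,\alpha\ge0$ and $\lambda\in\RR$. The system is \emph{fully parabolic} if $\tau>0$ and \emph{parabolic--elliptic} if $\tau=0$. Throughout, $\Omega$ is either $\RR^d$ or a smooth bounded domain with homogeneous Neumann conditions. When $\tau=0$, we assume $\alpha>0$ on bounded domains, and on $\RR^d$ we define $c$ by the fundamental solution.

\subsection{Background}

\subsubsection{Singularity formation without damping}
Let $\mu=0$ and $d\ge3$. For $\tau=0$, self-similar blowup solutions were found in \cite{HMV,BCKSV}, and an infinite family in dimensions $3\le d\le9$ is described in \cite{NWZ}. Their stability is studied in \cite{GS,CZ,LSZ}. For $\tau>0$, Winkler \cite{W13} proved finite-time blowup of radial solutions in a ball by means of the free energy; see \cite{LZ} for a recent criterion. The free energy is no longer monotone once damping is present.

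\subsubsection{The parabolic--elliptic system with damping}
For $\tau=0$ and $d\ge3$, solutions on bounded domains are global if $\mu>\frac{d-2}d$ \cite{TW} and also if $\mu=\frac{d-2}d$ \cite{KS}. For a variant of the signal equation in a ball, Fuest \cite{F} proved blowup when $d\ge5$ and $\mu<\frac{d-4}d$, following results of Winkler \cite{W11,W18} on subquadratic damping.

The work closest to ours is that of Liu, Wang and Zhou \cite{LWZ}. For $\Omega=\RR^3$ and $\tau=\lambda=\alpha=0$, they constructed radial blowup solutions for every $\mu<\frac13$. Their solutions have length scale $(T-t)^\beta$ with $\beta<\frac12$, so that diffusion is a perturbation. They indicate, without proof, extensions to higher dimensions and to bounded domains. They leave open the existence of self-similar solutions with the natural exponent $\beta=\frac12$.

\subsubsection{The fully parabolic system with damping}
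For $\tau>0$, solutions on convex domains are bounded if $\mu$ is large \cite{W10}. Jiang \cite{J} recently showed that $\mu>\frac d4$ suffices for every $\tau$. Global weak solutions exist for all $\mu>0$ \cite{La}. Whether classical solutions can blow up for some $\mu>0$ and $d\ge3$ has remained open; see for example the introduction of \cite{TZK}.

\subsection{Main results}
For $\lambda=\alpha=0$, the system is invariant under parabolic scaling. We call a pair $(U,V)$ of smooth radial functions on $\RR^n$ a \emph{profile} for $(\tau,\mu)$ if, for some constant $k$, with $k=0$ when $\tau=0$,
\begin{equation}\label{profile}
\Delta U-\na\cdot(U\na V)-\mu U^2=U+\tfrac12y\cdot\na U,\qquad
\Delta V+U=k+\tfrac\tau2\,y\cdot\na V,
\end{equation}
if $U>0$ and $r^2U$ has a finite positive limit as $r=|y|\to\infty$, and if $r^3U'$, $rV'$, $r^2V''$ are bounded.

\begin{theorem}[Blowup in dimensions three and four]\label{thm:main}
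Let $d\in\{3,4\}$. There are positive numbers $\mu_0(d,\tau)$ and $\tau_0(d,\mu)$ with the following property. Assume that
\begin{itemize}
\item[(I)] $\tau\ge0$ is arbitrary and $0\le\mu<\mu_0(d,\tau)$, or
\item[(II)] $0\le\mu<\frac{d-2}d$ is arbitrary and $0\le\tau<\tau_0(d,\mu)$.
\end{itemize}
Then, for all $\Omega,\lambda,\alpha$ as above and every $x_0\in\Omega$, there are smooth nonnegative initial data, with $\rho_0\in C_0^\infty(\Omega)$ of arbitrarily small mass, for which the classical solution of \eqref{KSD} blows up at a finite time $T$. Moreover, for a profile $(U,V)$ and constants $C,\eta>0$,
\begin{equation}\label{asym}
\Big|\rho(t,x)-\frac1{T-t}\,U\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)\Big|\le C\big(T-t+|x-x_0|^2\big)^{-1+\eta/2}
\end{equation}
on $[0,T)\times\Omega$. In particular, the blowup is of type I and $x_0$ is the only blowup point.
\end{theorem}

\begin{theorem}[Blowup in higher dimensions]\label{thm:high}
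Let $d\ge5$ and let $\Omega$ be a ball or $\RR^d$. Then \eqref{KSD} has a finite-time blowup solution with smooth nonnegative data and $\rho_0\in C_0^\infty(\Omega)$ in regime \textup{(I)}. The same holds in regime \textup{(II)}, provided that
\begin{equation}\label{exc}
\tfrac d2-\tfrac1{1-\mu}\notin\big\{\tfrac13,\tfrac15,\tfrac17,\dots\big\}.
\end{equation}
The full conclusion of Theorem \ref{thm:main}, for arbitrary $\Omega$, holds in regime \textup{(I)} if $d\le9$, and in regime \textup{(II)} if $\mu>\frac{d-4}{d-2}$ and \eqref{exc} holds.
\end{theorem}

Both theorems rest on the following result.

\begin{theorem}[Existence of profiles]\label{thm:profile}
\mbox{}
\begin{itemize}
\item[(a)] Let $n\ge3$ and $\max\{0,\frac{n-4}{n-2}\}<\mu<\frac{n-2}n$. If $n\ge5$, assume \eqref{exc} with $d=n$. Then a profile exists on $\RR^n$ for $\tau=0$ and for all sufficiently small $\tau>0$.
\item[(b)] Let $3\le n\le9$ and $\tau>0$. Then a profile exists on $\RR^n$ for all sufficiently small $\mu\ge0$. For $\mu=0$ there are infinitely many.
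\end{itemize}
\end{theorem}

\noindent\textit{Comments on the theorems.}

\smallskip
\noindent\textit{1. The fully parabolic system.} Regime (I) contains the minimal model $\tau=\alpha=1$. It answers the question recalled above affirmatively in every dimension $d\ge3$. To our knowledge, profiles with $\tau>0$ are new even for $\mu=0$.

\smallskip
\noindent\textit{2. The sharp range.} At $\tau=0$, regime (II) is optimal by \cite{TW,KS}. It extends the blowup result of \cite{LWZ} to dimension four and to arbitrary domains, with the lower-order terms included, and it carries the whole range over to small $\tau>0$. Theorem \ref{thm:profile}(a) also settles the question of \cite{LWZ} on self-similar solutions with the natural scaling; see Remark \ref{rem:none} for the converse.

\smallskip
\noindent\textit{3. What is not proved.} One would like to know the exact threshold in $\mu$ for each fixed $\tau>0$. We do not determine it, and our constants $\mu_0,\tau_0$ are not explicit. The restriction \eqref{exc} comes from a resonance in our shooting argument which we could not resolve for $d\ge5$. We make no claim of stability.

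\subsection{Proof strategy}
On length scales much larger than $\sqrt{T-t}$, the term $\tau\pa_tc$ dominates $\Delta c$. The ansatz of \cite{LWZ} is therefore not suited to $\tau>0$. We work at the parabolic scale, where $\tau$ and $\mu$ are both invariant, and keep all terms of \eqref{profile}.

\subsubsection{Shooting in the sharp range}
For $\tau=0$ we count the intersections of $U$ with the constant $\frac1{1-\mu}$, as Troy \cite{T} and Lepin \cite{Le} did for the semilinear heat equation. Put $\delta=\frac n2-\frac1{1-\mu}$, which is positive exactly when $\mu<\frac{n-2}n$. Solutions starting near the constant intersect it about $\frac n{2\delta}$ times. After a large excursion, a solution returns to the constant at a large radius and intersects it about $\frac1\delta$ times. The mismatch between these two numbers produces a profile.

\subsubsection{Gluing for arbitrary $\tau$}
For $\mu=0$ we glue a concentrated steady state to the singular steady state $2(n-2)r^{-2}$, as in \cite{CRS,NWZ}. For $\tau>0$ the outer problem is a system of fourth order, and we prove its nondegeneracy for every $\tau$ by a monodromy argument. Both constructions give a zero of nonzero degree of a planar matching map, so the profiles persist when $(\tau,\mu)$ is perturbed.

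\subsubsection{Localization}
We pass from a profile to a solution of finite mass by removing finitely many unstable modes. This idea is used in \cite{CRS,CZ,LiZ}. Here we only need a bound on the essential spectrum in a weighted $L^\infty$ space. In higher dimensions we place a lower-dimensional profile along a sphere, as Rapha\"el \cite{R} did for the Schr\"odinger equation.

\subsection{Structure of the paper}
Section \ref{sec:far} defines the matching map. Sections \ref{sec:shoot} and \ref{sec:glue} prove parts (a) and (b) of Theorem \ref{thm:profile}. Section \ref{sec:lin} treats the linearized flow, and Section \ref{sec:nl} proves Theorems \ref{thm:main} and \ref{thm:high}.

\subsection{Notations}
We write $\nu=n-2$, $D=r\pa_r$ and $\la z\ra=(1+|z|^2)^{1/2}$. The inequality $A\lesssim B$ means $A\le CB$ with $C$ depending only on the fixed parameters. When we consider a sequence of solutions we omit the index; limits and $o(1)$ then refer to the sequence, and assertions hold for all large indices.

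\section{The profile equation near infinity}\label{sec:far}

In the variables $g=r^2U$ and $w=-rV'$, system \eqref{profile} becomes
\begin{gather}
(D+\nu-2)(Dg-2g+gw)-\mu g^2=\tfrac{r^2}2Dg,\label{eqg}\\
Dw=g-\nu w-kr^2+\tfrac\tau2r^2w.\label{eqw}
\end{gather}
Equation \eqref{eqw} holds for some constant $k$ if and only if
\begin{equation}\label{eqw2}
D^2w+\big(\nu-2-\tfrac\tau2r^2\big)Dw-2\nu w=(D-2)g.
\end{equation}

\begin{lemma}[Far-field solutions]\label{lem:far}
For every $K_0\ge2$ there is $R_0$ with the following property. Let $R\ge R_0$, $\tau\ge0$, $\mu\in[0,1]$, $K_0^{-1}<g_R<K_0$ and $|w_R|<K_0$. Then \eqref{eqg}, \eqref{eqw2} has exactly one solution on $[R,\infty)$ such that $(g,w)(R)=(g_R,w_R)$, $w$ is bounded and $\sup(|g|+|Dg|)\le2K_0$. Moreover:
\begin{enumerate}
\item $g\ge(2K_0)^{-1}$, $\ r^2|Dg|+|w|+|Dw|\le C(K_0)$, and $k=0$ if $\tau=0$.
\item The map $\mathcal G(g_R,w_R;\tau,\mu)=(Dg(R),Dw(R))$ is continuous, and analytic in $(g_R,w_R)$.
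\item The solutions of the linearized system with $g,Dg,w$ bounded are exactly the derivatives of $(g,w)$ with respect to $(g_R,w_R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first solve \eqref{eqw2} for given $g$. Put $K_1=\max\{|w_R|,\frac1{2\nu}\sup|(D-2)g|\}$. If a solution exceeds $K_1$, then $w>K_1$ and $Dw>0$ at some point. From that point on, $Dw>0$ and $D(Dw+\nu w)\ge2\nu(w-K_1)$, so $w$ is unbounded. Hence bounded solutions satisfy $|w|\le K_1$ and are unique. One exists, as a limit of solutions of Dirichlet problems on $[R,R']$.

Each interval $[r,er]$ contains a point where $|Dw|\le2K_1$. Since $\frac\tau2r^2+2-\nu\ge-\nu$, integrating \eqref{eqw2} backwards from that point gives $|Dw|\lesssim K_1$. Thus $(w,Dw)$ is a bounded linear function of $(w_R,g)$, uniformly in $\tau$ and $R$.

Next, \eqref{eqg} has the form $D^2g-\frac{r^2}2Dg=\mathcal N$, where $\mathcal N$ is a quadratic polynomial in $g,Dg,w,Dw$. For bounded $Dg$ this is equivalent to
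\[
Dg(r)=-\int_r^\infty e^{(r^2-s^2)/4}\,\mathcal N(s)\,\frac{ds}s ,
\]
and the right side is at most $2r^{-2}\sup|\mathcal N|$ in modulus. With $g(R)=g_R$, this defines a contraction of the ball $\sup(|g|+|Dg|)\le2K_0$, with constant $O(R^{-2})$. This gives existence, uniqueness and the bounds in (1). If $\tau=0$, these bounds and \eqref{eqw} force $k=0$. The contraction is a polynomial map, which gives analyticity, and its linearization gives (3). Continuity follows from uniqueness and the Arzel\`a--Ascoli theorem.
\end{proof}

For given $U(0)$ and $k$, system \eqref{profile} has a unique local solution $(U,V')$ that is regular at $r=0$, and it depends analytically on $U(0),k,\tau,\mu$. If it extends to $[0,R]$ with $(g,w)(R)$ in the range of Lemma \ref{lem:far}, we define the \emph{matching map}
\begin{equation}\label{match}
\calM(U(0),k;\tau,\mu)=(Dg,Dw)(R)-\mathcal G\big(g(R),w(R);\tau,\mu\big)\in\RR^2 .
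\end{equation}
If $\calM=0$ and $U>0$ on $[0,R]$, then $(U,V)$ is a profile. We will find zeros by the Poincar\'e--Miranda theorem: a continuous map from a rectangle to $\RR^2$ vanishes somewhere if its $j$-th component has opposite signs on the $j$-th pair of opposite sides, $j=1,2$.

\section{Existence of profiles via shooting}\label{sec:shoot}

In this section we prove Theorem \ref{thm:profile}(a). Until the last step, $\tau=k=0$. Set
\[
p=\frac1{1-\mu},\qquad\delta=\frac n2-p,\qquad\delta_0=\frac\delta n,\qquad\ell=\frac1\delta,\qquad\ell_0=\frac n{2\delta}.
\]
The hypotheses say that $p>1$ and $0<\delta<1$, and that $\ell$ is not an odd integer if $n\ge5$. With $u=U/p$, $v=u-1$ and $b=\frac r2+V'$, system \eqref{profile} reads
\begin{equation}\label{ode}
u''+\Big(\frac{n-1}r-b\Big)u'+uv=0,\qquad(r^{n-1}b)'=r^{n-1}(\delta-pv).
\end{equation}
We consider the regular solution with $u(0)=a\in(0,1)\cup(1,\infty)$, up to the first zero $Z(a)\le\infty$ of $u$. There $b\le r/2$. Hence $E=\frac12u'^2+\frac13u^3-\frac12u^2+\frac16\ge0$ satisfies $E'\le rE$, and the solution does exist up to $Z(a)$.

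Let $N(a)\le\infty$ be the number of zeros of $v$ in $(0,Z(a))$. Zeros of $u$ and $v$ are simple. Therefore $N$ is lower semicontinuous, and it is locally constant on $\{Z<\infty\}$. A critical point of $u$ is a strict maximum if $u>1$, and a strict minimum if $0<u<1$.

\begin{lemma}\label{lem:good}
If $Z(a)=\infty$ and $N(a)<\infty$, then $(U,V)$ is a profile and $Dg\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The function $u$ is eventually monotone. If $u\to\infty$, then eventually $b<0$ and $u''\le-1$, which is absurd. So $u$ has a finite limit, $u'$ is integrable and $b/r$ is bounded. Dividing \eqref{ode} by $r$ and integrating gives $u'/r=-\int_1^ruv\,ds/s+O(1)$. Hence the limit is $0$ or $1$. If it is $1$, then $b\sim\delta_0r$ and $vv'<0$ for large $r$. So $v''$ has the sign of $v'$, which contradicts $v\to0$.

Thus $u$ decreases to $0$ and $b\sim r/2$. With $B'=b$, integration from infinity gives
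\[
-\frac{u'(r)}{u(r)}=\int_r^\infty e^{B(r)-B(s)}\Big(\frac sr\Big)^{n-1}\frac{u(s)}{u(r)}\,(1-u(s))\,ds .
\]
This shows first that $u'/u=O(1/r)$, and then that $-ru'/u\to2$. So $u=O(r^{-3/2})$ and $b=\frac r2+O(r^{-1/2})$. Using the formula once more, $-ru'/u=2+O(r^{-3/2})$. Hence $g$ has a finite positive limit and $Dg\to0$. Finally, $w$ and $Dw$ are bounded by \eqref{eqw}.
\end{proof}

\subsection{Spikes}
Fix $q\in(\max\{1,\frac n2-1\},p)$, then $\theta\in(\max\{\frac12,\frac1q\},1)$, and then $\Lambda>2$ with
\[
q\theta(\Lambda-1)>\Lambda,\qquad(p-q)\Lambda\ge n .
\]
Let $K$ be a large constant depending on these. We will use the elementary inequality
\begin{equation}\label{elem}
s\,r_0^{n-1}+r^n-r_0^n\ge r^{n-1}(s+r-r_0),\qquad0\le s\le r_0\le r .
\end{equation}

\begin{lemma}[Escape]\label{lem:escape}
Let $0<u(r_0)\le2$ and $b(r_0)\ge K$. Let $\hat u$ be the constant $0$, the constant $1$, or a solution of \eqref{ode} on $[r_0,\infty)$ with $\hat b(r_0)=b(r_0)$, $0<\hat u\le\frac12$ and $r|\hat u'|\le1$. Put $e=u-\hat u$ and let $\vartheta\in\{\frac15,\theta\}$. Suppose that $e\ne0$ and $e'/e>\vartheta b$ immediately to the right of $r_0$. Then this remains true until $u$ reaches $0$ (if $e<0$) or $\Lambda$ (if $e>0$). This happens at a finite $r_1$, and
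\begin{equation}\label{blower}
b(r)\ge\delta_0\big(b(r_0)+r-r_0\big)\quad\text{on }[r_0,r_1].
\end{equation}
\end{lemma}

\begin{proof}
As long as $0<u<\Lambda$, $e'/e\ge\vartheta b$ and $b\ge\delta_0K$, we have $\int v_+\le\int e_+\le\Lambda/(\vartheta\delta_0K)$. Then \eqref{ode}, and \eqref{elem} with $s=2b(r_0)$, give $b\ge\delta_0(2b(r_0)+r-r_0)-1$. This improves \eqref{blower}. Next,
\[
e''+\Big(\frac{n-1}r-b\Big)e'+(u+\hat u-1)e=(b-\hat b)\hat u',
\]
where the right side is absent if $\hat u$ is constant. Since $|e|$ increases, $|b-\hat b|\le\frac pnr|e|\le r|e|$. So $\omega=e'/e$ satisfies $\omega'\ge\omega(b-\frac{n-1}r-\omega)-\Lambda-1$. As $r\ge2b$ and $b'\le\frac n2$, we get $(\omega-\vartheta b)'>0$ whenever $\omega=\vartheta b$. Thus both inequalities persist, and $|e|$ grows exponentially.
\end{proof}

The lemma applies in particular, with $\hat u=1$, at any zero of $v$ where $b\ge K$.

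We say that a sequence of solutions has a \emph{spike} at $r_1$ if
\[
u(r_1)=\Lambda,\qquad u'(r_1)\ge\theta(\Lambda-1)b(r_1),\qquad b(r_1)\to\infty .
\]
The spike is \emph{strong} if $b(r_1)\gtrsim r_1$. We also regard a sequence with $a\to\infty$ as having a strong spike at $r_1=0$. An upward escape in Lemma \ref{lem:escape}, with $\vartheta=\theta$ and $b(r_1)\to\infty$, ends in a spike.

Let $H$ be a solution of
\begin{equation}\label{hermite}
H''-\delta\xi H'+H=0
\end{equation}
that is positive and of polynomial growth at $-\infty$. It is unique up to a positive factor, and solutions independent of $H$ grow like $e^{\delta\xi^2/2}$, up to a power, at $-\infty$. The eigenvalues of $-\pa_\xi^2+\delta\xi\pa_\xi$ are $j\delta$, $j\ge0$. So by Sturm's theorem $H$ has $\lceil\ell\rceil$ real zeros. If $\ell\in\NN$, then $H$ is a Hermite polynomial of degree $\ell$. Otherwise $H'/H\sim\delta\xi$ as $\xi\to+\infty$.

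\begin{lemma}[Descent]\label{lem:descent}
After a spike at $r_1$ there are points $r_1<r_2<r_3<r_0$ and numbers $\ep\to0^+$ such that $v>0$ on $[r_1,r_3]$, $v(r_2)=\Lambda-1$, $b(r_0)=0$, $r_0\to\infty$ and $r_0-r_3\to K/\delta$. Moreover:
\begin{enumerate}
\item $b(r_0+\xi)\to\delta\xi$ and $\ep^{-1}v(r_0+\xi)\to H(\xi)$ in $C^1_{\rm loc}(\RR)$, and $H>0$ on $(-\infty,-K/\delta]$.
\item For a constant $v_1\in(0,1)$, we have $|v'|\le\frac15|b|v$ at all points of $[r_2,r_3]$ where $v\le v_1$.
\item If the spike is strong and $\ell\ge3$, then $\ep=o(r_0^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma=-b$ and $\omega=-v'/v$.

\smallskip
\noindent\textit{Step 1. Return to the level $\Lambda$.} By Lemma \ref{lem:good} there is a first $r_2>r_1$ with $u(r_2)=\Lambda$, and $u'(r_2)<0$. The flux $J=r^{n-1}u^q(qu'/u-b)$ satisfies
\begin{equation}\label{flux}
J'=r^{n-1}u^q\Big[q(q-1)\Big(\frac{u'}u\Big)^2+(p-q)u+q-\frac n2\Big].
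\end{equation}
So $J'\gtrsim r^{n-1}u^{q+1}$ on $[r_1,r_2]$. Also $J(r_2)\le\Lambda^qr_2^{n-1}\gamma(r_2)$.

If $r_1>0$, then $J(r_1)\gtrsim b(r_1)r_1^{n-1}$, and \eqref{elem} gives $\gamma(r_2)\gtrsim b(r_1)+r_2-r_1$. If $a\to\infty$, then $u'\le0$ and $b\le0$ on $[0,r_2]$. So $\Delta u\ge-a^2$, and $u\ge a/2$ for $r\le a^{-1/2}$. Hence $r_2^{n-1}\gamma(r_2)\gtrsim r_2^n+a^{q+1-n/2}$. In both cases
\begin{equation}\label{atr2}
\gamma(r_2)\to\infty,\qquad r_2^{n-1}\gamma(r_2)\to\infty,\qquad0<\omega(r_2)<\theta\gamma(r_2),
\end{equation}
the last because $J(r_2)>0$. For a strong spike we also have $\gamma(r_2)\gtrsim r_2$.

\smallskip
\noindent\textit{Step 2. The region $\gamma\ge K$.} Put $\vartheta=\omega/\gamma$ and $\Theta=\omega\gamma$. By \eqref{ode},
\begin{align}
\vartheta'&=-\gamma\vartheta(1-\vartheta)+\gamma^{-1}\big(u+\vartheta(\tfrac n2-pu)\big),\label{vartheta}\\
\Theta'&=\gamma\Big\{u-\Theta\Big[1-\vartheta+\frac{2(n-1)}{r\gamma}+\frac{n/2-pu}{\gamma^2}\Big]\Big\}.\label{Theta}
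\end{align}
While $\gamma\ge K$, equation \eqref{vartheta} preserves $0<\vartheta<\theta$, so $v$ stays positive and decreases. By Lemma \ref{lem:good} there is a first $r_3>r_2$ with $\gamma(r_3)=K$. For $\vartheta\in[\frac15,\theta]$ we have $-\vartheta'\gtrsim\gamma$. So $\{\vartheta>\frac15\}$ is an initial part of $[r_2,r_3]$ on which $\int\omega\lesssim1$. This proves (2).

The function $r^{n-1}\gamma+\delta_0r^n$ increases on $[r_2,r_3]$. By \eqref{atr2}, it follows that $r_3\to\infty$ and $\min_{[r_2,r_3]}r\gamma\to\infty$. It also follows that $\gamma(r)\lesssim K+r_3-r$ for $\max\{r_2,r_3/2\}\le r\le r_3$, and hence $r_3-r_2\to\infty$. Now \eqref{Theta} gives $\Theta'\ge\gamma(1-1.05\,\Theta)$, so
\begin{equation}\label{omegalow}
\omega\ge0.9/\gamma\quad\text{on }[r_2+1,r_3].
\end{equation}
Thus $\int_{r_2}^{r_3}\omega\to\infty$, that is, $v(r_3)\to0$.

Suppose that the spike is strong and $\delta\le\frac13$. Fix $\kappa>0$ with $(n-1)\kappa\le\frac1{60}$ and $\gamma(r_2)\ge\kappa r_2$. Let $r_4$ be the last point of $[r_2,r_3]$ where $\gamma=\kappa r$. On $[r_4,r_3]$ we have $\gamma'\ge-\delta-(n-1)\kappa\ge-0.35$, so $\gamma\le K+0.35(r_3-r)$. At $r=r_4$ this gives $r_3-r_4\gtrsim r_3$. Integrating \eqref{omegalow}, we obtain $v(r_3)\lesssim r_3^{-0.9/0.35}=o(r_3^{-2})$.

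\smallskip
\noindent\textit{Step 3. The limit.} Since $v(r_3)\to0$, $0<\omega(r_3)<K$ and $r_3\to\infty$, continuous dependence gives $b(r_3+\xi)\to-K+\delta\xi$ locally uniformly. So $b$ has a zero $r_0=r_3+K/\delta+o(1)$. Every subsequential limit of $v(r_0+\xi)/v(r_3)$ solves \eqref{hermite}. By (2), it is positive and $O(e^{\delta\xi^2/10})$ for $\xi\le-K/\delta$. Hence it is a positive multiple of $H$. This proves (1) and (3) with $\ep=v(r_3)/H(-K/\delta)$.
\end{proof}

\begin{remark}\label{rem:none}
There is no profile with $\tau=0$ and $\frac{n-2}n\le\mu<1$. Indeed, \eqref{flux} with $q=n/2\le p$ gives $J\ge0$, whereas $J\to-\frac12\lim(r^2u)^{n/2}<0$ for a profile.
\end{remark}

\subsection{Resonances}
As $a\to1$, the function $v/(a-1)$ converges in $C^1_{\rm loc}$ to the regular solution $\varphi$ of
\[
\varphi''+\Big(\frac{n-1}r-\delta_0r\Big)\varphi'+\varphi=0,\qquad\varphi(0)=1,
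\]
and $b\to\delta_0r$. This is the Kummer function ${}_1F_1(-\ell_0;\frac n2;\frac12\delta_0r^2)$, which has $\lceil\ell_0\rceil$ positive zeros. If $\ell_0\in\NN$, it is a Laguerre polynomial. Otherwise $\varphi'/\varphi\sim\delta_0r$ at infinity. When $\varphi$ or $H$ is a polynomial, the fate of $v$ is decided by the next order.

\begin{lemma}\label{lem:res}
Consider one of the following situations.
\begin{itemize}
\item[(A)] $\ell_0\in\NN$, and $a\to1$ from the side on which $(a-1)\varphi(r)\to-\infty$ as $r\to\infty$. Put $r_0=0$, $\beta=\delta_0$, $\ep=|a-1|$ and $Q=\operatorname{sgn}(a-1)\varphi$.
\item[(B)] $\ell\in\NN$ and there is a strong spike. Put $\beta=\delta$ and $Q=H$, and take $r_0,\ep$ from Lemma \ref{lem:descent}.
\end{itemize}
Write $\xi=r-r_0$. Then there is $\xi_*\to\infty$ such that, for $0\le\xi\le\xi_*$, we have $v=o(1)$ and $b=\beta\xi+o(1)$, and the only zeros of $v$ are those converging to zeros of $Q$. At $\xi=\xi_*$,
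\[
v'/v=\tfrac14\beta\xi_*\quad\text{in case \textup{(A)}},\qquad v'/v=-\tfrac14\beta\xi_*\quad\text{in case \textup{(B)}}.
\]
\end{lemma}

\begin{proof}
\textit{Step 1. A Green identity.} We have $b=b_0-pI$, where $b_0=\delta_0(r-r_0^nr^{1-n})$ and $I=r^{1-n}\int_{r_0}^rvs^{n-1}ds$. Let
\[
\calL=\pa_r^2+\Big(\frac{n-1}r-b_0\Big)\pa_r,\qquad W=r^{n-1}\exp\Big(-\int_{r_0}^rb_0\Big),
\]
and in case (B) divide $W$ by $r_0^{n-1}$. Then $(\calL+1)v=-v^2-pIv'$, so for any function $\Psi$,
\begin{equation}\label{green}
\big(W(\Psi v'-\Psi'v)\big)'=-W\big[\Psi(v^2+pIv')+v(\calL+1)\Psi\big].
\end{equation}
In case (A) we take $\Psi=Q$, so that $(\calL+1)\Psi=0$. In case (B) we use the variable $\zeta=(r^n-r_0^n)/(nr_0^{n-1})=\xi+O(\xi^2/r_0)$, in which
\begin{gather*}
\calL=\pa_\zeta\,\sigma\,\pa_\zeta-\delta\zeta\pa_\zeta,\\
\sigma=\Big(1+\frac{n\zeta}{r_0}\Big)^{2-\frac2n}=1+\frac{2(n-1)}{r_0}\zeta+\frac{(n-1)(n-2)}{r_0^2}\zeta^2+O\Big(\frac{|\zeta|^3}{r_0^3}\Big).
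\end{gather*}
If $\sigma$ is replaced by this quadratic polynomial, $\calL$ acts triangularly on polynomials in $\zeta$, with diagonal entries $-j\delta+j(j+1)(n-1)(n-2)r_0^{-2}$. We let $\Psi$ be its eigenpolynomial of degree $\ell$, normalized so that $\Psi\to H$. Then, for $|\xi|=o(r_0)$,
\[
(\calL+1)\Psi=\kappa_0r_0^{-2}\Psi+O\big(r_0^{-3}\la\xi\ra^{\ell+1}\big),\qquad\kappa_0=\ell(\ell+1)(n-1)(n-2)>0 .
\]

\smallskip
\noindent\textit{Step 2. The interval of integration.} Put $\varrho=\ep$ in case (A) and $\varrho=\ep+r_0^{-2}$ in case (B). Define $L>0$ by $e^{-\beta L^2/2}=\varrho^2$. In case (B) we have $L\lesssim\sqrt{\log r_0}$, so $b_0=\beta\xi+o(1)$ and $W=(1+o(1))e^{-\beta\xi^2/2}$ for $|\xi|\le L$.

Fix $K_1>K/\delta$ such that $Q\ne0$ and $|Q'/Q|<\beta|\xi|/8$ for $|\xi|\ge K_1$. Let $[K_1,\xi_*]$ be the largest subinterval of $[K_1,L]$ starting at $K_1$ on which
\begin{equation}\label{cone}
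|v'|\le\tfrac14\beta|\xi||v| .
\end{equation}
Since $v/\ep\to Q$ locally, $\xi_*\to\infty$. On $[0,\xi_*]$ the function $v$ has no other zeros than those stated, and
\begin{equation}\label{dom}
|v|+|v'|+|I|\lesssim\ep\la\xi\ra e^{\beta\xi^2/8}\le\la L\ra\varrho^{1/2}\to0 .
\end{equation}
In case (B), \eqref{cone} also holds on $[-L,-K_1]$. Indeed, moving to the left, as long as \eqref{cone} holds we have \eqref{dom}. Hence $r>r_2$, $v\le v_1$ and $b=\beta\xi+o(1)$, and Lemma \ref{lem:descent}(2) improves \eqref{cone}.

We integrate \eqref{green} over $[0,\xi_*]$ in case (A) and over $[-L,\xi_*]$ in case (B). By \eqref{dom}, a boundary term at $\pm L$ is $O(\ep L^C\varrho^{3/2})=o(\ep\varrho)$. By dominated convergence,
\begin{equation}\label{mel}
W(\Psi v'-\Psi'v)\big|_{\xi_*}=-C_1\ep^2-C_2\,\ep\,r_0^{-2}+o(\ep\varrho).
\end{equation}
The second term is absent in case (A), and $C_2=\kappa_0\int e^{-\beta\xi^2/2}H^2>0$ in case (B). Here $C_1=\int W_\infty Q(Q^2+pI_QQ')$, where $W_\infty$ and $I_Q$ are the limits of $W$ and $I/\ep$.

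\smallskip
\noindent\textit{Step 3. Signs.} Consider case (B). If $\ell\ge3$, then $\ep=o(r_0^{-2})$. If $\ell=2$, then $H$ is a positive multiple of $\xi^2-2$ and $I_Q=\int_0^\xi H$. The moments $2,12,120$ of the Gaussian of variance $2$ show that $C_1$ is a positive multiple of $2+p$. In both cases the right side of \eqref{mel} is negative and of size $\ep\varrho$.

In case (A) we claim that $C_1<0$. Put $j=\ell_0$, $\varkappa=\frac n2-1$, $s=\frac12\delta_0r^2$ and $P_j^\varkappa=(-1)^jL_j^\varkappa(s)$, with $L_j^\varkappa$ the Laguerre polynomial. Then $Q$ is a negative multiple of $P=P_j^\varkappa$, and $W\,dr$ is a positive multiple of $s^\varkappa e^{-s}ds$. The standard Laguerre identities give
\[
P=P_j^{\varkappa+1}+P_{j-1}^{\varkappa+1},\qquad I_P\,\pa_rP=\frac{s\,P_j^{\varkappa+1}P_{j-1}^{\varkappa+1}}{j+\varkappa+1}.
\]
It therefore suffices to use the classical positivity of the triple integrals $\int_0^\infty P_{i_1}^\varkappa P_{i_2}^\varkappa P_{i_3}^\varkappa s^\varkappa e^{-s}ds$, for the parameters $\varkappa$ and $\varkappa+1$ (see \cite{A}). From $\sum_iP_i^\varkappa t^i=(1+t)^{-\varkappa-1}e^{st/(1+t)}$, their generating function is
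\[
\Gamma(\varkappa+1)\,(1-t_1t_2-t_2t_3-t_3t_1-2t_1t_2t_3)^{-\varkappa-1}.
\]
Its coefficients are nonnegative, and that of $(t_1t_2t_3)^j$ is positive. So the right side of \eqref{mel} is positive and of size $\ep\varrho$.

In both cases it follows that $\xi_*<L$, so equality holds in \eqref{cone} at $\xi_*$. There $\Psi v>0$ and $|\Psi'/\Psi|\lesssim1/\xi_*$. Hence the left side of \eqref{mel} has the sign of $v'/v$.
\end{proof}

\begin{corollary}\label{cor:count}
Put $h=\lfloor\ell\rfloor+1$.
\begin{enumerate}
\item For $a$ near $1$ we have $N(a)\ge\lceil\ell_0\rceil$, with equality on at least one side of $1$.
\item Every spike is followed by at least $\lceil\ell\rceil$ zeros of $v$.
\item Assume that $\ell\notin\NN$ or that the spike is strong. If $h$ is odd, the spike is followed by exactly $h$ zeros of $v$, and then $u$ vanishes. If $h$ is even, it is followed by $h$ zeros of $v$ and then by another spike.
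\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds follow from the convergence to $\varphi$ and $H$. For equality in (1), take the side on which $(a-1)\varphi$ is eventually negative, and apply Lemma \ref{lem:escape} with $\hat u=1$ and $\vartheta=\frac15$. We start at a large fixed radius if $\ell_0\notin\NN$, and at $\xi_*$ if $\ell_0\in\NN$.

For (3) with $\ell\notin\NN$, apply Lemma \ref{lem:escape} with $\hat u=1$ and $\vartheta=\theta$ at $r_0+\xi$, where $\xi\to\infty$ slowly. If $\ell\in\NN$, then $v$ has $\ell$ zeros between the spike and $r_0+\xi_*$. Beyond that point $(v'/v)'\le-(v'/v)^2$, so $v$ has one more zero within distance $4/(\beta\xi_*)$. At this zero $b\to\infty$, and Lemma \ref{lem:escape} applies. In both cases the sign of $v$ after the $h$-th zero is $(-1)^h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}(a)}
Call $a$ \emph{good} if $Z(a)=\infty$ and $N(a)<\infty$.

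\smallskip
\noindent\textit{Step 1. Small $a$.} As $a\to0$, we have $b\to r/2$ and $u/a\to{}_1F_1(1;\frac n2;\frac{r^2}4)$ locally. The logarithmic derivative of this limit is asymptotic to $r/2$. So Lemma \ref{lem:escape} applies at a large fixed radius with $\hat u=0$ and $\vartheta=\theta$. Since $r_1\to\infty$, \eqref{blower} shows that there is a strong spike.

\smallskip
\noindent\textit{Step 2. Near a good point.} Let $a_*$ be good. By Lemma \ref{lem:good}, for suitable $K_0$ and large $R$, its solution is a far-field solution on $[R,\infty)$, and $b(R)>K$. For $a$ near $a_*$, let $\hat u$ be given by the far-field solution with the same values of $(g,w)$ at $R$ as $u$. For large $R$ it satisfies the hypotheses of Lemma \ref{lem:escape}.

Let $\Phi(a)$ be the first component of $\calM(pa,0;0,\mu)$. It is analytic and has the sign of $u'(R)-\hat u'(R)$. By Lemma \ref{lem:escape}, $N(a)=N(a_*)$ if $\Phi(a)\le0$. If $a\to a_*$ and $\Phi(a)>0$, then $u$ crosses $1$ and reaches $\Lambda$ at some $r_1\to\infty$. By \eqref{blower} this is a strong spike.

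\smallskip
\noindent\textit{Step 3. A change of sign.} Put $N_*=h$ if $h$ is odd and $N_*=\lceil\ell_0\rceil$ if $h$ is even. Let $\mathcal A=\{a:N(a)\le N_*\}$. This set is relatively closed in $(0,1)\cup(1,\infty)$.

Let $h$ be odd. Then $\ell\ge2$, and $(n,\ell)\ne(3,2)$ because $p>1$. So $\ell_0>\ell+1\ge h$. By Corollary \ref{cor:count}, $\mathcal A$ contains all large $a$ and no $a$ near $1$.

Let $h$ be even. Then a strong spike is followed by more than $N_*$ zeros. For $\ell\notin\NN$ this follows by iterating Corollary \ref{cor:count}(3). If $\ell\in\NN$, then $\ell$ is odd, so $n\le4$, and parts (3) and (2) give at least $2\ell+1>N_*$ zeros. Hence $\mathcal A$ contains an interval adjacent to $1$, but no $a$ near $0$ or $\infty$.

In both cases some nondegenerate component of $\mathcal A$ has an endpoint $a_*\notin\{0,1,\infty\}$. Since $N$ is not locally constant at $a_*$, this point is good. By Step 2 and Corollary \ref{cor:count}, a point $a$ near $a_*$ belongs to $\mathcal A$ if and only if $\Phi(a)\le0$. Thus $\Phi\le0$ on one side of $a_*$, while $\Phi>0$ at points arbitrarily close to $a_*$. By analyticity, $\Phi(a_1)\Phi(a_2)<0$ for some $a_1<a_*<a_2$ arbitrarily close to $a_*$.

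\smallskip
\noindent\textit{Step 4. Small $\tau$.} For $\tau=0$, the second component of $\calM(pa,k;0,\mu)$ equals $-kR^2$, by \eqref{eqw} and Lemma \ref{lem:far}(1). So for small $k_0>0$ the Poincar\'e--Miranda conditions hold strictly on $[a_1,a_2]\times[-k_0,k_0]$, and $U>0$ on $[0,R]$ for these parameters. Both properties persist for small $\tau\ge0$, which gives a profile. \qed

\section{Existence of profiles via gluing}\label{sec:glue}

In this section we prove Theorem \ref{thm:profile}(b). Let $1\le\nu\le7$ and $\tau>0$. Until the last step, $\mu=0$. Define $m$ by the first equation below. Then \eqref{eqg}--\eqref{eqw} is equivalent to
\[
Dg=g(2-w)+\tfrac{r^2}2(g-\nu m),\qquad Dm=g-\nu m,\qquad Dw=g-\nu w-kr^2+\tfrac\tau2r^2w .
\]
For a regular solution, $m=r^{-\nu}\int_0^rUs^{n-1}ds$. The \emph{singular solution} is $(g,m,w)=(2\nu,2,2)$ with $k=\tau$. With $k=\tau+k'$, the deviation $X=(g-2\nu,m-2,w-2)$ satisfies
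\begin{equation}\label{dev}
DX=(\mathsf A+r^2\mathsf B)X-k'r^2e_3-(X\cdot e_1)(X\cdot e_3)\,e_1,
\end{equation}
where
\[
\mathsf A=\begin{pmatrix}0&0&-2\nu\\1&-\nu&0\\1&0&-\nu\end{pmatrix},\qquad
\mathsf B=\frac12\begin{pmatrix}1&-\nu&0\\0&0&0\\0&0&\tau\end{pmatrix}.
\]
The eigenvalues of $\mathsf A$ are $-\nu$ and $-\frac\nu2\pm i\omega_0$, with $\omega_0=\frac12\sqrt{\nu(8-\nu)}>0$. The corresponding eigenvectors are $e_2$ and a conjugate pair $e_\pm$. We fix $R$ as in Lemma \ref{lem:far} with $K_0=20$.

\subsection{The outer problem}
Let $\mathcal S$ be the four-dimensional complex space of solutions $(X,k')$ of the linear part of \eqref{dev}, with $k'$ an unknown constant. The Frobenius method gives the basis
\[
X_0=O(r^2),\qquad X_\pm=r^{-\nu/2\pm i\omega_0}\big(e_\pm+O(r^2)\big),\qquad X_*=r^{-\nu}\big(e_2+O(r^2)\big).
\]
Here $k'=1$ for $X_0$ and $k'=0$ for the others, and the terms $O(r^2)$ are entire functions of $\zeta=r^2$. The solutions that are $O(r^{-\nu/2})$ at the origin form the space $\calI=\operatorname{span}(X_0,X_+,X_-)$. Let $\calT$ be the space of solutions with $X$ and $DX$ bounded as $r\to+\infty$. By Lemma \ref{lem:far}(3), $\dim\calT=2$.

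\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
For every $\tau>0$, we have $X_0\notin\calT$ and $\calT\not\subset\calI$.
\end{lemma}

\begin{proof}
In this proof $(g,m,w)$ denote the components of $X$.

\smallskip
\noindent\textit{Step 1. Continuation to complex $\zeta$.} Put $Y=Dm=g-\nu m$ and $P=k'-\frac\tau2w$. The linear system becomes
\[
\pa_\zeta Y=\frac Y4-\frac{\nu(Y+2w)}{2\zeta},\qquad\pa_\zeta P=\frac{\tau P}4-\frac{\tau(Y+\nu m-\nu w)}{4\zeta},\qquad\pa_\zeta m=\frac Y{2\zeta}.
\]
Given $(m_\infty,w_\infty)\in\CC^2$, we set $k'=\frac\tau2w_\infty$ and solve
\begin{gather*}
Y=\int_\zeta^\infty e^{(\zeta-s)/4}\,\frac{\nu(Y+2w)}{2s}\,ds,\qquad P=\int_\zeta^\infty e^{\tau(\zeta-s)/4}\,\frac{\tau(Y+\nu m-\nu w)}{4s}\,ds,\\
m=m_\infty-\int_\zeta^\infty\frac Y{2s}\,ds,\qquad w=w_\infty-\frac2\tau P .
\end{gather*}
The integrals are taken along the rays $\zeta+e^{i\pi/4}[0,\infty)$. We work on the union of those rays that start in $\{\operatorname{Im}\zeta\ge0,\ |\zeta|\ge R_1\}$. On this set $|\zeta+te^{i\pi/4}|\gtrsim|\zeta|+t\gtrsim R_1$. So the equations define a contraction in the norm $\sup|\zeta|(|Y|+|P|)$, with constant $O(1/R_1)$. The resulting solution is holomorphic and belongs to $\calT$. The same construction works in the lower half-plane.

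Since $\dim\calT=2$, either construction yields all of $\calT$, and an element of $\calT$ is determined by $(m_\infty,w_\infty)$. Therefore every $X\in\calT$ has a limit as $|\zeta|\to\infty$, uniformly in $|\arg\zeta|\le\pi$, and this limit determines $X$.

If $X_0\in\calT$, then $X_0$ is a bounded entire function vanishing at $0$. So $X_0=0$, which contradicts $k'=1$.

\smallskip
\noindent\textit{Step 2. Odd $\nu$.} The monodromy $\mathsf M:X(\zeta)\mapsto X(e^{2\pi i}\zeta)$ fixes $X_0$, and it multiplies $X_+$, $X_-$, $X_*$ by numbers different from $1$. Suppose that $\calT\subset\calI$. Then $\calT$ and $\mathsf M\calT$ are planes in the three-dimensional space $\calI$. So $\mathsf MX=\tilde X$ for some nonzero $X,\tilde X\in\calT$. Letting $|\zeta|\to\infty$ along $\arg\zeta=-\pi$, we see that $X$ and $\tilde X$ have the same limit, so $X=\tilde X$. Then $X$ is a multiple of $X_0$, contrary to Step 1.

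\smallskip
\noindent\textit{Step 3. Even $\nu$.} The series $m=\sum_{j\ge0}m_j\zeta^{-j}$, $w=\sum_{j\ge0}w_j\zeta^{-j}$, with $k'=\frac\tau2w_0$, solve the system if
\[
(j+1)m_{j+1}=2j(\nu-2j)m_j-2\nu w_j,\qquad\tfrac\tau2w_{j+1}=(\nu-2j)(w_j-m_j).
\]
For $j<\nu/2$ this step is invertible, since $2j(\nu-2j)\le\nu^2/4<2\nu$. So we may choose $(m_0,w_0)$ such that $(m_{\nu/2},w_{\nu/2})=(1,0)$. All later coefficients then vanish. This solution lies in $\calT$ and has $m\sim r^{-\nu}$ at the origin, so it is not in $\calI$.
\end{proof}

\subsection{The inner problem}

\begin{lemma}\label{lem:inner}
There is $C_*\in\CC\setminus\{0\}$ with the following property. Fix $K_2>0$ and consider the regular solution with $U(0)=\ep^{-2}$ and $k'=\ep^{\nu/2}\kappa$, where $|\kappa|\le K_2$. For small $\ep$ it exists on $[0,R]$ and $U>0$ there. As $\ep\to0$, uniformly in $\kappa$,
\[
\ep^{-\nu/2}X(R)=\Re\big(C_*\ep^{-i\omega_0}X_+(R)\big)+\kappa X_0(R)+o(1).
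\]
\end{lemma}

\begin{proof}
On bounded intervals of $s=r/\ep$, the solution converges to the regular steady state. This steady state has $m=w$, $g>0$ and
\[
Dg=g(2-w),\qquad Dw=g-\nu w .
\]
The function $\frac12(w-2)^2+g-2\nu\log g$ is proper and has derivative $-\nu(w-2)^2$. So the orbit converges to the focus $(2\nu,2)$, as is classical \cite{JL}. Its deviation is therefore $\Re(C_*s^{-\nu/2+i\omega_0}e_+)+O(s^{-\nu})$ for some $C_*\ne0$.

Fix a large $s_0$ and put $\mathcal Z(r)=(r/\ep)^{\nu/2}|X(r)|$. For small $\ep$ we have $\mathcal Z(\ep s_0)\lesssim1$. Since $\|s^{\mathsf A}\|\lesssim s^{-\nu/2}$ for $s\ge1$, variation of constants in \eqref{dev} gives
\[
\mathcal Z(r)\lesssim1+\int_{\ep s_0}^r\Big(t^2\mathcal Z+K_2t^{2+\nu/2}+(t/\ep)^{-\nu/2}\mathcal Z^2\Big)\frac{dt}t .
\]
For large $s_0$, Gronwall's inequality and a continuity argument give $\mathcal Z\lesssim1$ on $[\ep s_0,R]$, with a constant independent of $s_0$. In particular $g>0$ on $(0,R]$.

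Let $X^+$ be the $e_+$-coordinate of $X$. By \eqref{dev},
\[
D\big[(r/\ep)^{\nu/2-i\omega_0}X^+\big]=O\big(r^2+(r/\ep)^{-\nu/2}\big).
\]
Hence $(r/\ep)^{\nu/2-i\omega_0}X^+(r)=\frac12C_*+O(r^2+s_0^{-\nu/2})+o(1)$, where $s_0$ is arbitrarily large. Now take a sequence $\ep\to0$ along which $\kappa$ and $\ep^{-i\omega_0}$ converge. Every local limit of $\ep^{-\nu/2}X$ solves the linear system with $k'=\lim\kappa$, and it is $O(r^{-\nu/2})$. So it lies in $\calI$, and the last formula identifies its coefficients along $X_\pm$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}(b)}
The right side of \eqref{match} is a smooth function of $(X(R),k')$ that vanishes at the singular solution. By Lemma \ref{lem:far}(3), its differential there is a surjective map $\calM'$ from the real solutions in $\mathcal S$ to $\RR^2$, whose kernel is the real part of $\calT$. By Lemma \ref{lem:nondeg}, $\calM'X_0\ne0$ and $\mathcal S=\calT+\calI$. So $\calM'$ maps the real part of $\calI$ onto $\RR^2$.

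Choose linear coordinates on $\RR^2$ in which $\calM'X_0=(0,1)$. Lemma \ref{lem:inner} then gives
\[
\ep^{-\nu/2}\calM(\ep^{-2},\tau+\ep^{\nu/2}\kappa;\tau,0)=\big(C_1\cos(\omega_0\log\ep+\theta_1),\ \kappa+C_2\cos(\omega_0\log\ep+\theta_2)\big)+o(1),
\]
with $C_1\ne0$. Take $K_2=|C_2|+1$. Let $\ep$ range between two consecutive extrema of the first cosine, sufficiently close to $0$, and let $|\kappa|\le K_2$. On this rectangle the Poincar\'e--Miranda conditions hold strictly, and $U>0$ on $[0,R]$. Both properties persist for small $\mu\ge0$. This gives a profile, and for $\mu=0$ every such rectangle gives one. \qed

\section{Linear theory}\label{sec:lin}

From now on we fix a profile on $\RR^n$ and place the blowup time at $t=0$. For $t<0$ and $z\in\RR^n$, let
\[
\rho_*=\frac1{|t|}U\Big(\frac z{\sqrt{|t|}}\Big),\qquad c_*=V\Big(\frac z{\sqrt{|t|}}\Big)-\frac k\tau\log|t|,\qquad\varpi=(|z|^2+|t|)^{1/2}.
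\]
If $\tau=0$, we replace the logarithm by the function of $t$ that makes $c_*$ vanish on $|z|=1$. Then $(\rho_*,c_*)$ solves \eqref{KSD} on $\RR^n$ with $\lambda=\alpha=0$. The definition of a profile gives
\begin{equation}\label{star}
\varpi^{-2}\lesssim\rho_*\lesssim\varpi^{-2},\qquad|\na c_*|\lesssim\varpi^{-1},\qquad|c_*|\lesssim1+|\log\varpi|\qquad(-1\le t<0).
\end{equation}
For the last bound when $\tau>0$, note that $|\pa_tc_*|\lesssim\varpi^{-2}$ by the equation.

\begin{lemma}[Weighted kernel estimates]\label{lem:kernel}
Let $\Sigma\subset\RR^d$ be a point or a round sphere, of codimension $n$, and let $\varpi(t,x)=(\operatorname{dist}(x,\Sigma)^2+|t|)^{1/2}$.
\begin{enumerate}
\item Let $i\in\{0,1\}$, $0\le\varsigma<\frac12$, $\sigma+2\varsigma+i>2$ and $G_i(s,x)=s^{-(d+i)/2}e^{-|x|^2/(C_0s)}$. Then
\[
\int_{-\infty}^t\int_{\RR^d}G_i(t-t',x-x')\,|t'|^{-\varsigma}\varpi(t',x')^{-\sigma}\,dx'dt'\lesssim\varpi(t,x)^{2-i-2\varsigma-\sigma}.
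\]
\item If $1<\sigma<n$, then $\int_{\RR^d}|x-x'|^{1-d}\varpi(t,x')^{-\sigma}dx'\lesssim\varpi(t,x)^{1-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=t-t'\le|t'|$. Then $\varpi(t',x)\le\varpi(t',x')(1+|x-x'|/\sqrt s)$ and $\varpi(t',x)^2=\varpi(t,x)^2+s$. So the integral in (1) is $\lesssim\int_0^\infty s^{-i/2-\varsigma}(\varpi(t,x)^2+s)^{-\sigma/2}ds$, which has the stated size. For (2), the integral of $\varpi^{-\sigma}$ over $B(x,s)$ is $\lesssim s^d\max\{s,\varpi(t,x)\}^{-\sigma}$, because $\sigma<n$. We then sum over dyadic $s$.
\end{proof}

The linearized system on $\RR^n$, with forcing $(f_0,f_1)$, is
\begin{equation}\label{lin}
\begin{cases}
\pa_t\phi=\Delta\phi-\na\cdot(\phi\na c_*+\rho_*\na\psi)-2\mu\rho_*\phi+f_0+\na\cdot f_1,\\
\tau\pa_t\psi=\Delta\psi+\phi .
\end{cases}
\end{equation}
For $\tau=0$ we take $\na\psi=\na(-\Delta)^{-1}\phi$ and $\psi(t,0)=0$, and no initial value is given for $\psi$. Solutions are understood in the sense of Duhamel's formula.

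\begin{proposition}\label{prop:lin}
There are $\eta\in(\frac14,\frac13)$ and a finite-dimensional space $E\subset C_0^\infty(\RR^n)^2$ with the following property. Let $T>0$, and let $f_0,f_1$ be continuous on $[-T,0)\times\RR^n$ with
\begin{equation}\label{force}
|f_i|\le|t|^{-\eta/2}\varpi^{i-4+2\eta},\qquad i=0,1 .
\end{equation}
Then \eqref{lin} has a solution on $[-T,0)$, depending linearly on $(f_0,f_1)$, such that
\begin{equation}\label{linest}
|\phi|\lesssim\varpi^{\eta-2},\qquad|\na\psi|\lesssim\varpi^{\eta-1},\qquad|\psi|\lesssim T^{\eta/2}+|z|^\eta .
\end{equation}
Its initial value is $\big(T^{\eta/2-1}\phi_0,T^{\eta/2}\psi_0\big)(z/\sqrt T)$, where $(\phi_0,\psi_0)\in E$ has norm $\lesssim1$. The constants do not depend on $T$.
\end{proposition}

\begin{proof}
By scaling we may take $T=1$.

\smallskip
\noindent\textit{Step 1. The renormalized flow.} Let $\mathcal Y$ be the Banach space of continuous pairs $(\phi,\na\psi)$ such that $\la z\ra^{3/2}\phi$ and $\la z\ra^{1/2}\na\psi$ vanish at infinity, with the corresponding supremum norm. If $\tau=0$, we keep only $\phi$, and Lemma \ref{lem:kernel}(2) controls $\na\psi$. Pairs with $\phi,\psi\in C_0^\infty$ are dense in $\mathcal Y$, since $\psi=o(|z|^{1/2})$ can be cut off.

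Let $L>1$. On $[-1,-L^{-2}]$, system \eqref{lin} is a Volterra equation in $\mathcal Y$ with kernel $O((t-t')^{-1/2})$, so it is well posed. For zero forcing, define
\[
S:(\phi,\na\psi)(-1,z)\longmapsto(L^{-2}\phi,L^{-1}\na\psi)(-L^{-2},z/L).
\]
Let $S_0$ be the same map for the uncoupled equations $\pa_t\phi=\Delta\phi$ and $\tau\pa_t\psi=\Delta\psi$. The heat semigroup is bounded on the weighted spaces over bounded time intervals, and $\la z\ra\le L\la z/L\ra$. Hence $\|S_0\|\le C_0L^{-1/2}$, with $C_0$ independent of $L$. Fix $L$ with $C_0L^{-1/2}<L^{-1/3}$.

By Duhamel's formula and \eqref{star}, the operator $S-S_0$ maps the unit ball to uniformly H\"older continuous pairs with $|\phi|\lesssim\la z\ra^{-5/2}$ and $|\na\psi|\lesssim\la z\ra^{-3/2}$. So it is compact. Consequently the spectrum of $S$ of modulus at least $L^{-1/3}$ consists of finitely many eigenvalues of finite multiplicity.

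Choose $\eta\in(\frac14,\frac13)$ such that none of them has modulus $L^{-\eta}$. Let $\Pi$ be the spectral projection onto those of modulus greater than $L^{-\eta}$. By density, there is a space $E$ of smooth compactly supported pairs that $\Pi$ maps isomorphically onto its range.

\smallskip
\noindent\textit{Step 2. Choice of the initial value.} Let $\mathsf X_j\in\mathcal Y$ be the solution at time $-L^{-2j}$, rescaled as in the definition of $S$ with $L^j$ in place of $L$. The homogeneous system is invariant under this rescaling, while the bound \eqref{force} gains a factor $L^{-\eta j}$. Hence
\[
\mathsf X_{j+1}=S\mathsf X_j+F_j,\qquad\|F_j\|\lesssim L^{-\eta j},
\]
where $F_j$ depends linearly on the forcing. Choose $\mathsf X_0\in E$ with $\Pi\mathsf X_0=-\sum_{j\ge0}S^{-j-1}\Pi F_j$. Then
\[
\Pi\mathsf X_j=-\sum_{i\ge j}S^{j-i-1}\Pi F_i,\qquad(1-\Pi)\mathsf X_j=S^j(1-\Pi)\mathsf X_0+\sum_{i<j}S^{j-i-1}(1-\Pi)F_i .
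\]
So $\|\mathsf X_j\|\lesssim L^{-\eta j}$. Undoing the scaling and using $\eta>\frac14$, we get for all $t\in[-1,0)$
\[
|\phi|+\varpi^{-1}|\na\psi|\lesssim|t|^{\eta/2-1/4}\varpi^{-3/2}\le|t|^{-\eta/2}\varpi^{2\eta-2}.
\]

\smallskip
\noindent\textit{Step 3. The final bounds.} By this estimate and \eqref{star}, the terms of \eqref{lin} that involve $\rho_*$ or $c_*$ satisfy \eqref{force} up to a constant. Lemma \ref{lem:kernel}(1) now gives $|\phi|\lesssim\varpi^{\eta-2}$. Then part (1) or part (2) of that lemma gives $|\na\psi|\lesssim\varpi^{\eta-1}$. The bound on $\psi$ follows by integrating in space if $\tau=0$. If $\tau>0$, it follows from Duhamel's formula and $|\phi|\lesssim|t|^{\eta/2-1}$.
\end{proof}

\section{Nonlinear analysis}\label{sec:nl}

We treat two geometric settings at once.
\begin{itemize}
\item[(G1)] $n=d$, the domain $\Omega$ is arbitrary, $x_0\in\Omega$, $z=x-x_0$ and $\mathbf a=0$.
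\item[(G2)] $n<d$, and $\Omega$ is $\RR^d$ or a ball centered at $0$. Write $x=(x',x'')\in\RR^{n-1}\times\RR^{d-n+1}$, and fix $s_0>0$ smaller than the radius of $\Omega$. Put $z=(x',|x''|-s_0)$ and $\mathbf a=\frac{d-n}{s_0+z_n}e_n$. All functions and vector fields are taken symmetric under $O(d-n+1)$ acting on $x''$.
\end{itemize}
In both settings $\Sigma=\{z=0\}$ has codimension $n$ and $|z|=\operatorname{dist}(x,\Sigma)$. Near $\Sigma$ we identify functions and vector fields of $x$ with those of $z$. Then $\Delta_x=\Delta_z+\mathbf a\cdot\na$ and $\na_x\cdot F=\na_z\cdot F+\mathbf a\cdot F$. Operators without a subscript act in $x$.

We use the following standard facts (see \cite{EI}). On bounded time intervals, the Neumann heat kernel of $\Omega$ is bounded by $CG_0$, and its gradient in either variable is bounded by $CG_1$, with $G_i$ as in Lemma \ref{lem:kernel}. The Green function of $-\Delta+\alpha$ has gradient $O(|x-x'|^{1-d})$.

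\begin{proposition}[Localization]\label{prop:loc}
Assume that a profile for $(\tau,\mu)$ exists on $\RR^n$, and that \textup{(G1)} or \textup{(G2)} holds. Then for every small $T>0$, system \eqref{KSD} has a classical solution on $[-T,0)$ such that
\[
|\rho-\rho_*|\lesssim\varpi^{\eta-2}.
\]
Its initial data are smooth and nonnegative, and $\rho(-T)\in C_0^\infty(\Omega)$ can be taken of arbitrarily small mass.
\end{proposition}

\begin{proof}
Let $0\le\chi_0,\chi\le1$ be smooth functions of $z$, supported in a small neighborhood of $\Sigma$. We take $\chi_0=1$ near $\Sigma$ and $\chi=1$ near the support of $\chi_0$. Let $T\le1$. Let $\mathcal F$ be the Banach space of continuous pairs $f=(f_0,f_1)$ on $[-T,0)\times\overline\Omega$, with $f_0$ scalar and $f_1$ a vector field, and with norm
\[
\|f\|=\max_{i=0,1}\ \sup\ |t|^{\eta/2}\,\varpi^{2-\eta}\min\{\varpi,1\}^{2-i-\eta}\,|f_i| .
\]
All constants below are independent of $T$.

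\smallskip
\noindent\textit{Step 1. Ansatz.} Let $\|f\|\le1$. Let $(\phi,\psi)$ be given by Proposition \ref{prop:lin} for the forcing $\big(\chi_0(f_0+\mathbf a\cdot f_1),\chi_0f_1\big)$. Put $\tilde\rho=\rho_*+\phi$ and $\tilde c=c_*+\psi$. Let $\phi_1$ and $\psi_1$ solve
\begin{align*}
(\pa_t-\Delta)\phi_1&=(1-\chi_0)f_0+\na\cdot\big((1-\chi_0)f_1\big),\\
(\tau\pa_t-\Delta+\alpha)\psi_1&=\phi_1+(\chi\mathbf a+2\na\chi)\cdot\na\tilde c+(\Delta\chi-\alpha\chi)\tilde c,
\end{align*}
in $\Omega$, with zero initial values and zero total flux through $\pa\Omega$. If $\tau=0$, the second equation is solved by the Green function, and only $\na\psi_1$ is needed below. We set
\[
\rho=\chi\tilde\rho+\phi_1,\qquad c=\chi\tilde c+\psi_1 .
\]
By construction, the second equation of \eqref{KSD} holds exactly.

The forcing for $\phi_1$ is $O(|t|^{-\eta/2}\la z\ra^{\eta-2})$. So the kernel bounds give $|\phi_1|\lesssim\la z\ra^{\eta-2}$. By \eqref{star} and \eqref{linest}, the forcing for $\psi_1$ is then $O(\varpi^{2\eta-2})$. Since $1<2-2\eta<n$, Lemma \ref{lem:kernel} applies. Altogether,
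\begin{equation}\label{outer}
|\phi_1|\lesssim\la z\ra^{\eta-2},\qquad|\na\psi_1|\lesssim\varpi^{2\eta-1}.
\end{equation}

\smallskip
\noindent\textit{Step 2. The residual.} Put $\mathbf F=\tilde\rho\na\tilde c-\phi\na\psi$ and $\mathbf d=\chi\mathbf a+2\na\chi$. By \eqref{lin},
\[
(\pa_t-\Delta_z)\tilde\rho=-\na_z\cdot\mathbf F-\mu(\tilde\rho^2-\phi^2)+\chi_0f_0+\na_x\cdot(\chi_0f_1).
\]
Multiplying by $\chi$ and adding the equation for $\phi_1$, we find, in the sense of distributions,
\[
\pa_t\rho-\Delta\rho+\na\cdot(\rho\na c)-\lambda\rho+\mu\rho^2=(f_0-\calR_0)+\na\cdot(f_1-\calR_1),
\]
where
\begin{align*}
\calR_1&=\chi\mathbf F+\mathbf d\tilde\rho-\rho\na c,\\
\calR_0&=\lambda\rho+\mu\big(\chi(\tilde\rho^2-\phi^2)-\rho^2\big)-(\na\chi+\chi\mathbf a)\cdot\mathbf F-(\na\cdot\mathbf d-\Delta\chi)\tilde\rho .
\end{align*}
In the neighborhood of $\Sigma$ where $\chi=1$, these expressions reduce to
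\begin{align*}
\calR_1&=\mathbf a\tilde\rho-\phi\na\psi-\tilde\rho\na\psi_1-\phi_1\na c,\\
\calR_0&=\lambda\rho-\mu(\phi^2+2\tilde\rho\phi_1+\phi_1^2)-\mathbf a\cdot\mathbf F-(\na\cdot\mathbf a)\tilde\rho .
\end{align*}
By \eqref{star}, \eqref{linest} and \eqref{outer}, we have $|\calR_i|\lesssim\varpi^{i-4+2\eta}$ there. In the rest of $\Omega$, the same estimates give $|\calR_i|\lesssim\la z\ra^{\eta-2}$. Hence $\calR=(\calR_0,\calR_1)$ satisfies $\|\calR(f)\|\lesssim T^{\eta/2}$.

The functions $\phi,\psi,\phi_1,\na\psi_1$ are affine in $f$, and $\calR$ is quadratic in them. So the same estimates give $\|\calR(f)-\calR(\tilde f)\|\lesssim T^{\eta/2}\|f-\tilde f\|$ on the unit ball. For small $T$ there is therefore a fixed point $f=\calR(f)$.

\smallskip
\noindent\textit{Step 3. Conclusion.} For this $f$ we have $f_1=-\rho\na c$ near $\pa\Omega$. So $(\rho,c)$ is a weak solution of \eqref{KSD}, including the boundary conditions, with $\rho$ and $\na c$ bounded on $[-T,t]$ for each $t<0$. By parabolic regularity it is classical. The bound on $\rho-\rho_*$ follows from \eqref{linest} and \eqref{outer}.

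The initial density is $\chi(\rho_*+\phi)(-T)$, which lies in $C_0^\infty(\Omega)$. Here $\phi(-T)=O(T^{\eta/2-1})$ is supported in $|z|\lesssim\sqrt T$, where $\rho_*(-T)\gtrsim T^{-1}$. So for small $T$,
\[
0\le\rho(-T)\le2\chi\rho_*(-T)\lesssim\chi|z|^{-2},
\]
with an absolute constant depending only on the profile. Since $n\ge3$, the mass is as small as we wish if the support of $\chi$ is small. For $\tau>0$, the function $c(-T)$ is smooth and compactly supported. We make it nonnegative by adding a constant, which does not affect $\rho$. Finally, $\rho$ solves a linear parabolic equation with bounded coefficients on each $[-T,t]$, so it remains nonnegative and of finite mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $d\in\{3,4\}$, Theorem \ref{thm:profile} with $n=d$ gives a profile in both regimes, except at $\tau=\mu=0$. There we use the explicit profile \cite{BCKSV}
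\[
U=\frac{4\nu(2n+r^2)}{(2\nu+r^2)^2},\qquad V=-2\log(2\nu+r^2).
\]
Proposition \ref{prop:loc} in setting (G1) and a translation in time give \eqref{asym}. By \eqref{star}, the blowup is of type I and occurs only at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
The last assertion of the theorem follows in the same way, with $n=d$. For the others, we may use a profile in any dimension $3\le n\le d$, in setting (G2) if $n<d$. In regime (I), and whenever $\mu=0$, we take $n=3$.

In regime (II) with $\mu>0$, put $p=\frac1{1-\mu}\in(1,\frac d2)$. If $2p\le d-1$, we take $n=\lceil2p\rceil+1\le d$. Then $\delta=\frac n2-p\in[\frac12,1)$, so $1/\delta$ is not an odd integer. If $2p>d-1$, we take $n=d$. Then $0<\delta<\frac12$, and $1/\delta$ is not an odd integer by \eqref{exc}. In both cases Theorem \ref{thm:profile}(a) applies, and Proposition \ref{prop:loc} gives a solution that blows up on $\Sigma$.
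\end{proof}

\end{document}
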